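# Bernstein–von Mises Priors Exist Whenever Efficient Estimators Do, with an Application to Large Precision Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for differentiable functionals of a dominated model, proper priors satisfying the semiparametric Bernstein–von Mises theorem exist if and only if asymptotically efficient estimators exist. No smoothness, entropy or dimension condition is needed beyond what the estimator needs. One sequence of priors serves countably many functionals and every parameter at which the estimator is efficient. Under stronger conditions the prior can be chosen independently of the sample size, and the convergence holds almost surely in total variation. For $p\times p$ precision matrices whose Cholesky factor has tails of order $k^{-\alpha}$, we obtain a Bernstein–von Mises theorem for the entries for every $\alpha>3/4$, with no restriction on $p$. No prior achieves this for $\alpha\le 3/4$ when $p>9n$. The priors come from a variational construction, and we do not claim that they are computationally practical.

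## 1 Introduction

A precision matrix whose dimension $p$ exceeds the sample size $n$ can be estimated only under structural assumptions. For ordered variables, it is natural to assume that its modified Cholesky factor is nearly banded (Bickel and Levina, 2008). Lee and Lee (2017) derived posterior convergence rates for this class, and Liu and Ren (2020) found its minimax rates under the spectral and Frobenius norms.

A convergence rate does not say whether credible sets can be trusted. The usual justification is the Bernstein–von Mises (BvM) theorem: the posterior of a functional is asymptotically normal, is centered at an efficient estimator, and has the efficient variance. Gao and Zhou (2016) proved such theorems for covariance and precision matrices when $p$ grows more slowly than $n$. Efficient frequentist inference for the entries is possible even when $p\gg n$ (Ren et al., 2015).

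This gap occurs throughout Bayesian nonparametrics. The general BvM theorems of Castillo (2012), Bickel and Kleijn (2012) and Castillo and Rousseau (2015) need conditions on the prior that exclude bias. Robins and Ritov (1997) and Ritov et al. (2014) gave models in which natural priors fail although simple frequentist estimators work. Remedies include priors adapted to a particular model (Ray and van der Vaart, 2020) and corrections applied to the posterior (Yiu et al., 2025). Maleki et al. (2026, Section 6.4) list posterior inference for functionals among the open directions in high-dimensional statistics. The basic question is whether some genuine prior satisfies the BvM theorem whenever efficient estimation is possible.

In this paper, we show that the answer is yes. A prior spread along a least favorable submodel through one parameter satisfies the BvM theorem near that parameter. The difficulty is that these local priors interfere when they are mixed. We prove that they can always be combined into one prior which performs almost as well as each of them, on the data that each generates.

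Several earlier results and ideas are close to ours. Ritov et al. (2014) showed that a uniformly $\sqrt n$-consistent estimator makes the posterior $\sqrt n$-consistent at almost every parameter under the prior. Hoffmann, Rousseau and Schmidt-Hieber (2015) studied generic priors attaining minimax rates. Müller and Norets (2016) and Duanmu, Roy and Smith (2023) used fixed-point arguments to find priors whose credible sets have frequentist coverage, on finite and compact parameter spaces. None of these gives a limiting shape of the posterior at every parameter. Our construction uses the selection argument of Ekeland (1974), and a first-order condition over mixing measures in the spirit of Lindsay (1983). The local analysis follows Le Cam's treatment of the parametric case.

Section 2 gives the definitions, and Section 3 states the results. The prior is described in Section 4. Section 5 discusses limitations, and Section 6 contains the proofs.

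## 2 Preliminaries

### 2.1 Norms and Notations

We write $|v|$ for the Euclidean norm, $\|A\|$ and $\|A\|_F$ for the spectral and Frobenius norms, and $\mathcal C_p$ for the positive definite $p\times p$ matrices. For probability measures on $\mathbb R^m$, let
$$
d_{TV}(P,Q)=\sup_{B\text{ Borel}}|P(B)-Q(B)|,\qquad d_K(P,Q)=\sup_{H\text{ half-space}}|P(H)-Q(H)|.
$$
Both distances are convex in $P$ and invariant under invertible affine maps. Neither increases when coordinates are dropped. If $Q$ is a nondegenerate normal law, the suprema can be restricted to countable classes, so the distances used below are measurable. Convergence to $N(0,I)$ in $d_K$ is equivalent to weak convergence. In either distance, $N(c,S)\to N(0,I)$ if and only if $(c,S)\to(0,I)$.

### 2.2 The Model and the Prior

For each $n$, the data $\mathbf X_n$ have a density $f_{n,\theta}(x)$ with respect to a $\sigma$-finite measure. The parameter $\theta$ lies in a measurable space $\Theta_n$, and the density is jointly measurable in $(\theta,x)$. Nothing else is assumed about the model.

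A prior is a probability measure on $\Theta_n$ that does not depend on the data. For a prior $\pi$, put $f_{n,\pi}=\int f_{n,\theta}\,\pi(d\theta)$, and let $\mathbb P_{n,\pi}$ and $\mathbb E_{n,\pi}$ refer to this density. The posterior is denoted by $\pi(\cdot\mid\mathbf X_n)$. Where it is undefined, every distance or loss involving it is set to $1$.

The object of inference is a list $\psi_n=(\psi_{n1},\psi_{n2},\dots)$ of $r\le\infty$ measurable real functions on $\Theta_n$. A superscript $(m)$ denotes the first $\min(m,r)$ coordinates of a list, or the corresponding leading block of a matrix.

### 2.3 Parameter Class

Our main example is
$$
X_1,\dots,X_n\overset{iid}{\sim}N_p(0,\Omega^{-1}),\qquad \Omega=(\omega_{ij})\in\mathcal C_p,\qquad p=p_n. \tag{1}
$$
Write $\Omega=(I-A)^TD^{-1}(I-A)$, with $A=(a_{ij})$ strictly lower triangular and $D$ diagonal. For $0<\epsilon_0<1$ and a decreasing function $\gamma$, the class $\mathcal U(\epsilon_0,\gamma)$ of Lee and Lee (2017) consists of the matrices with eigenvalues in $[\epsilon_0,\epsilon_0^{-1}]$ such that
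$$
\max_i\sum_{j<i-k}|a_{ij}|\le\gamma(k)\qquad\text{for all }k\ge1.
$$

### 2.4 Efficiency and the Bernstein–von Mises Property

Let $\theta_n\in\Theta_n$, and let $\mathbb P_n$ and $\mathbb E_n$ refer to $f_{n,\theta_n}$. Let $T_n$ be a list of $r$ statistics, which may depend on $\theta_n$. Let $V_n$ be a nonrandom $r\times r$ array with positive definite leading blocks.

**Definition.** The sequence $(\theta_n,T_n,V_n)$ is *regular* if the following holds for every $m$, with the superscripts $(m)$ suppressed. The vector $\Delta_n=V_n^{-1/2}(T_n-\psi_n(\theta_n))$ converges in law to $N(0,I)$, and there are measurable maps $h\mapsto\theta_n(h)\in\Theta_n$ such that, for each fixed $h$,
$$
\log\frac{f_{n,\theta_n(h)}}{f_{n,\theta_n}}=h^T\Delta_n-\frac{|h|^2}{2}+o_{\mathbb P_n}(1), \tag{2}
$$
$$
V_n^{-1/2}\{\psi_n(\theta_n(h))-\psi_n(\theta_n)\}\longrightarrow h. \tag{3}
$$
It is *exactly regular* if, for each $h$, (3) is an equality for all large $n$.

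This is local asymptotic normality along a least favorable submodel. It is a property of the model alone.

An *estimator* is a collection of statistics $(\hat\psi_{n,m},\hat V_{n,m})_{m\ge1}$ with $\hat V_{n,m}$ positive definite. It is *efficient* at the sequence if, for every $m$,
$$
d_{TV}\big(N(\hat\psi_{n,m},\hat V_{n,m}),\,N(T_n^{(m)},V_n^{(m)})\big)=o_{\mathbb P_n}(1).
$$
In words, it is asymptotically equivalent to $T_n$ and estimates $V_n$ consistently.

Priors $\Pi_n$ have the *BvM property in the distance $d$* at the sequence if, for every $m$,
$$
\mathbb E_n\,d\big(\Pi_n(\psi_n^{(m)}\in\cdot\mid\mathbf X_n),\,N(T_n^{(m)},V_n^{(m)})\big)\longrightarrow0. \tag{4}
$$

## 3 Main Results

### 3.1 Existence of Bernstein–von Mises Priors

**Theorem 3.1.**

(i) *For every estimator, there are priors $\Pi_n$ having the BvM property in $d_K$ at every regular sequence at which the estimator is efficient. There are also priors having the BvM property in $d_{TV}$ at every exactly regular sequence at which it is efficient.*

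(ii) *Conversely, for any priors $\Pi_n$, there is an estimator which is efficient at every sequence at which (4) holds with $d=d_K$.*

The priors in (i) depend only on the model, the functionals and the estimator. Since the theorem covers all sequences $\theta_n$, the posterior inherits any uniformity or adaptivity of the estimator.

Now consider i.i.d. data from a fixed dominated model $\{f_\theta:\theta\in\Theta\}$, with fixed functionals $\psi=(\psi_1,\psi_2,\dots)$. As in van der Vaart (1998, Section 25.3), call $\psi$ *differentiable* at $\theta$ if there are a linear space $\mathcal T_\theta\subset L_2(P_\theta)$ and functions $\tilde\psi_{\theta,k}$ in its closure with the following property. Each $g\in\mathcal T_\theta$ has a path $\theta_t$ such that, as $t\downarrow0$,
$$
\frac{f_{\theta_t}^{1/2}-f_\theta^{1/2}}{t}\to\frac12\,g f_\theta^{1/2}\ \text{ in }L_2,\qquad
\frac{\psi_k(\theta_t)-\psi_k(\theta)}{t}\to\mathbb E_\theta(\tilde\psi_{\theta,k}\,g)\ \text{ for all }k. \tag{5}
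$$
The $\tilde\psi_{\theta,k}$ are the efficient influence functions. Put $T_n=\psi(\theta)+n^{-1}\sum_l\tilde\psi_\theta(X_l)$ and $V_n=n^{-1}\mathrm{Cov}_\theta(\tilde\psi_\theta)$.

**Corollary 3.2.** *Suppose that $\psi$ is differentiable at every $\theta\in\Theta_0\subset\Theta$, with linearly independent efficient influence functions. The following are equivalent.*

(a) *There are statistics $\hat\psi_{nk}$ with $\hat\psi_{nk}=T_{nk}+o_{P_\theta}(n^{-1/2})$ for every $k$ and every $\theta\in\Theta_0$.*

(b) *There are priors $\Pi_n$ on $\Theta$ having the BvM property in $d_K$ at every $\theta\in\Theta_0$.*

Condition (a) is pointwise, and it does not ask for a variance estimator. Thus every theorem on efficient estimation in a dominated i.i.d. model has a Bayesian counterpart under the same hypotheses.

### 3.2 A Prior Not Depending on the Sample Size

The dependence of $\Pi_n$ on $n$ cannot be removed in general. In the model $N(\theta,1)$ with rational $\theta$, the sample mean is efficient, and (2) and (3) hold after rounding. But a fixed prior has an atom, and at that parameter the posterior mass of the atom tends to one by Doob's theorem.

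The dependence can be removed when the model contains whole least favorable curves. Consider i.i.d. data, one real functional $\psi$, an estimator $(\hat\psi_n,\hat V_n)$, and a sequence $\eta_n\to0$.

**Condition (F) at $\theta$.** There is a measurable curve $(\theta_t)_{|t|\le\tau}$, $\tau>0$, with $\theta_0=\theta$ and $\psi(\theta_t)=\psi(\theta)+t$, whose densities have a common support. On this support, $\ell_t=\log f_{\theta_t}$ has three $t$-derivatives, bounded uniformly in $(t,x)$. The information $I_t=\mathbb E_{\theta_t}\dot\ell_t^2$ satisfies $I_0>0$, and
$$
\sup_{|t|\le\tau}\mathbb P_{\theta_t}\Big(\Big|\sqrt n\{\hat\psi_n-\psi(\theta_t)\}-\frac{\sum_l\dot\ell_t(X_l)}{I_t\sqrt n}\Big|+\Big|n\hat V_n-\frac1{I_t}\Big|>\eta_n\Big)=O(n^{-3}). \tag{6}
$$

**Theorem 3.3.** *There is one prior $\Pi$ such that, for every $\theta$ satisfying (F),*
$$
d_{TV}\big(\Pi(\psi\in\cdot\mid X_1,\dots,X_n),\,N(\hat\psi_n,\hat V_n)\big)\longrightarrow0\qquad P_\theta\text{-almost surely}.
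$$

**Corollary 3.4.** *Let $\Theta$ be the set of positive continuous densities on $[0,1]$, and let $\psi(\theta)=\int\theta^2$. There are one prior $\Pi$ and an estimator with the following property. At every nonconstant $\theta$ that is Hölder continuous with some exponent $s>1/4$, the estimator is efficient and the conclusion of Theorem 3.3 holds.*

The exponent $1/4$ is the frequentist threshold for this functional (Bickel and Ritov, 1988). The earlier BvM theorems known to us need $s>1/2$ or a bias correction (Castillo and Rousseau, 2015).

### 3.3 Lower Bound and Bernstein–von Mises Theorem for Precision Matrices

In model (1), let $\psi_n$ list distinct entries $\omega_{ij}$, $i\le j$, whose positions may depend on $n$. The list may be infinite if $p\to\infty$, with entries that do not yet exist set to zero. For example, it may be a fixed enumeration of all entries. For the true matrix $\Omega$, put $Y_l=\Omega X_l$ and
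$$
T_{n,ij}=2\omega_{ij}-\frac1n\sum_{l=1}^nY_{li}Y_{lj},\qquad
V_{n,(ij)(i'j')}=\frac{\omega_{ii'}\omega_{jj'}+\omega_{ij'}\omega_{ji'}}{n}. \tag{7}
$$
These are the efficient centering and covariance of the unrestricted Gaussian model.

**Theorem 3.5.** *Let $\gamma(k)=Ck^{-\alpha}$ with $C>0$ and $0<\alpha\le3/4$, and let $p>9n$. For $\psi_n=\omega_{11}$, no priors satisfy (4) with $d=d_K$ uniformly over $\mathcal U(\epsilon_0,\gamma)$.*

**Theorem 3.6.** *Let $p=p_n$ be arbitrary. There are priors $\Pi_n$ on $\mathcal C_p$, depending only on $n$, $p$ and the list, such that*
$$
\sup_{\Omega\in\mathcal U(\epsilon_0,\gamma)}\mathbb E_\Omega\,d_{TV}\big(\Pi_n(\psi_n^{(m)}\in\cdot\mid\mathbf X_n),\,N(T_n^{(m)},V_n^{(m)})\big)\longrightarrow0
$$
*for every $m$, every $\epsilon_0$, and every $\gamma$ with $\gamma(k)=O(k^{-\alpha})$ for some $\alpha>3/4$.*

The same priors therefore cover exact banding, exponential decay and polynomial decay down to the exact threshold. Their credible intervals for the listed entries have asymptotically correct coverage, uniformly over each class.

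**Remark.** The proof shows that every sequence of precision matrices with eigenvalues in $[\epsilon_0,\epsilon_0^{-1}]$ is exactly regular. Hence Theorem 3.1 also applies to other structures, such as sparsity, in any regime where an efficient estimator is available.

## 4 Choice of the Prior

All the priors above come from one principle. Lee and Lee (2018) view a prior as a decision rule whose action is the posterior. We adopt this view and allow any bounded convex loss of the posterior.

Consider countably many models as in Section 2.2, indexed by $k$, with a common parameter space. Fix weights $\lambda_k>0$. Let $L_k(x,\rho)\in[0,1]$ be convex in the probability measure $\rho$, and suppose that $L_k(x,\pi(\cdot\mid x))$ is measurable in $x$ for each prior $\pi$. Define
$$
R(\nu,\pi)=\sum_k\lambda_k\,\mathbb E_{k,\nu}\,L_k\big(X,\pi(\cdot\mid X)\big)^2 .
$$
This is the risk of using the prior $\pi$ when the parameter is drawn from $\nu$.

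**Theorem 4.1.** *For every $\epsilon>0$, there is a prior $\Pi$ such that*
$$
R(\nu,\Pi)\le4R(\nu,\nu)+\epsilon\qquad\text{for all priors }\nu.
$$

The prior is built by repeatedly adding mass that lowers its own risk $R(\pi,\pi)$, weighted by total mass, until no worthwhile addition remains. For the BvM theorem, the loss is the distance from the posterior to the normal law supplied by the estimator, minus a small tolerance. The comparison priors $\nu$ live on least favorable submodels.

## 5 Discussion

Theorem 3.1 shows that the known failures of the semiparametric BvM theorem in dominated models are failures of particular priors. Whenever efficient estimation is possible, Bayes' rule applied to a suitable proper prior is also efficient.

The results have three limitations. First, the priors are tailored to the functionals and the estimator, and we give no efficient algorithm for their posteriors. Second, the approximation concerns finite-dimensional marginals. Theorem 3.6 does not give a simultaneous approximation for all $p(p+1)/2$ entries. Third, Condition (F) is only sufficient, and we do not characterize the models in which one prior works for all $n$.

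## 6 Proofs

### 6.1 Proof of Theorem 4.1

Take the disjoint union of the sample spaces. Let $\mu$ equal $\lambda_k$ times the $k$th dominating measure on the $k$th piece. For a nonzero finite measure $\pi$ with total mass $|\pi|$, put
$$
f_\pi=\int f_\theta\,\pi(d\theta),\qquad L_\pi(x)=L(x,\pi(\cdot\mid x)),\qquad \Phi(\pi)=\int L_\pi^2f_\pi\,d\mu .
$$
The function $f_\pi$ is finite almost everywhere. Also $\Phi(t\pi)=t\Phi(\pi)$, and $\Phi(\nu)=R(\nu,\nu)$ for a prior $\nu$. We may assume that some prior has $\Phi(\nu)<\infty$.

*Step 1: two properties of $\Phi$.* The posterior of $\pi+t\nu$ is a mixture of the posteriors of $\pi$ and $\nu$, with weights proportional to $f_\pi$ and $tf_\nu$. By convexity,
$$
L_{\pi+t\nu}^2f_{\pi+t\nu}\le\frac{(f_\pi L_\pi+tf_\nu L_\nu)^2}{f_\pi+tf_\nu}
=f_\pi L_\pi^2+tf_\nu L_\nu^2-\frac{tf_\pi f_\nu}{f_\pi+tf_\nu}(L_\pi-L_\nu)^2, \tag{8}
$$
with $0/0=0$. In particular, $\Phi$ is subadditive.

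Next, suppose that $\pi_j$ increases to a finite measure $\pi$. Where $0<f_\pi<\infty$, the posterior of $\pi$ is a mixture that gives weight $f_{\pi_j}/f_\pi\to1$ to the posterior of $\pi_j$. Thus $L_\pi\le L_{\pi_j}+1-f_{\pi_j}/f_\pi$. Fatou's lemma gives
$$
\Phi(\pi)\le\liminf_j\Phi(\pi_j). \tag{9}
$$

*Step 2: a starting measure.* Since $\mu$ is $\sigma$-finite, any family of measurable sets has a countable subfamily whose union contains each member up to a null set. Apply this to the sets $\{f_\nu>0\}$, for priors $\nu$ with $\Phi(\nu)<\infty$. Let $\nu_1,\nu_2,\dots$ be the selected priors, and put
$$
\pi_0=\sum_j\frac{2^{-j}}{1+\Phi(\nu_j)}\,\nu_j.
$$
Subadditivity and (9) give $\Phi(\pi_0)\le1$. Whenever $\Phi(\nu)<\infty$, we have $f_{\pi_0}>0$ almost everywhere on $\{f_\nu>0\}$.

*Step 3: adding mass.* Let $\delta=\epsilon/2$. Write $\pi\preceq\pi'$ if $\pi'-\pi$ is a nonnegative measure and
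$$
\Phi(\pi')+\delta|\pi'|\le\Phi(\pi)+\delta|\pi|.
$$
This relation is reflexive and transitive, and every $\pi'\succeq\pi_0$ has mass at most $1+1/\delta$. Choose $\pi_{j+1}\succeq\pi_j$ such that
$$
|\pi_{j+1}|-|\pi_j|\ge\tfrac12\sup\{|\pi'|-|\pi_j|:\pi'\succeq\pi_j\}.
$$
The $\pi_j$ increase to a finite measure $\pi$, and (9) shows that $\pi\succeq\pi_j$ for all $j$. If $\pi'\succeq\pi$, then
$$
|\pi'|-|\pi_j|\le2(|\pi_{j+1}|-|\pi_j|)\to0,
$$
so $\pi'=\pi$. Consequently, $\Phi(\pi+t\nu)>\Phi(\pi)-\delta t$ for every prior $\nu$ and every $t>0$.

*Step 4: the bound.* Let $\Phi(\nu)<\infty$. Integrating (8) and using Step 3,
$$
\int\frac{f_\pi}{f_\pi+tf_\nu}(L_\pi-L_\nu)^2f_\nu\,d\mu\le\Phi(\nu)+\delta .
$$
By Step 2, the fraction increases to $1$ almost everywhere on $\{f_\nu>0\}$ as $t\downarrow0$. Hence $\int(L_\pi-L_\nu)^2f_\nu\,d\mu\le\Phi(\nu)+\delta$. For $\Pi=\pi/|\pi|$, the inequality $L_\pi^2\le2L_\nu^2+2(L_\pi-L_\nu)^2$ gives $R(\nu,\Pi)\le4\Phi(\nu)+\epsilon$. ∎

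### 6.2 Proof of Theorem 3.1 and Corollary 3.2

**Proof of Theorem 3.1(i).** Take $d=d_K$ for the first assertion and $d=d_{TV}$ for the second.

*Step 1: the prior.* Put $t_m(a)=P(m+a\chi_m^2\ge a^2/m^2)$. For fixed $m$, this decreases exponentially as $a\to\infty$. Starting from $\lambda_1=1/2$, choose $a_m\ge2$ and $\lambda_{m+1}$ recursively so that
$$
t_m(a_m)\le\frac{\lambda_m}{m\,a_m^{m/2}},\qquad \lambda_{m+1}=\frac{\lambda_m}{2m\,a_m^{m/2}}. \tag{10}
$$
Then $\sum_k\lambda_k\le1$ and $\sum_{k>m}\lambda_k\le2\lambda_{m+1}$. For a prior $\pi$, define
$$
D_{nm}(\pi)=\max_{k\le m}\,d\big(\pi(\psi_n^{(k)}\in\cdot\mid\mathbf X_n),\,N(\hat\psi_{n,k},\hat V_{n,k})\big).
$$
The loss $L_m=(D_{nm}-1/m)_+$ is convex in the posterior. Apply Theorem 4.1 to countably many copies of the $n$th model, with these weights and losses and with $\epsilon=1/n$. Call the resulting prior $\Pi_n$.

*Step 2: a local prior.* Fix a regular sequence at which the estimator is efficient. If $d=d_{TV}$, assume that it is exactly regular. Fix $m$, and put
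$$
m'=\min(m,r),\qquad a=a_m,\qquad s=1-1/a.
$$
Let $w=N(0,(a-1)I_{m'})$, and let $\nu_n$ be the image of $w$ under $h\mapsto\theta_n(h)$. Write
$$
\Lambda_n(h)=f_{n,\theta_n(h)}/f_{n,\theta_n},\qquad \Lambda(h,z)=e^{h^Tz-|h|^2/2}\le e^{|z|^2/2}.
$$

For fixed $h$, the nonnegative variables $\Lambda_n(h)$ have means at most one. By (2), they converge in law to a variable with mean one, so they are uniformly integrable. It follows that, for each $K$,
$$
\mathbb E_n\big[\,|\Lambda_n(h)-\Lambda(h,\Delta_n)|\,1\{|\Delta_n|\le K\}\big]\to0.
$$
This expectation is at most $1+e^{K^2/2}$. Dominated convergence in $h$ and tightness of $\Delta_n$ give
$$
\int|\Lambda_n(h)-\Lambda(h,\Delta_n)|\,w(dh)=o_{\mathbb P_n}(1). \tag{11}
$$
Therefore
$$
\frac{f_{n,\nu_n}}{f_{n,\theta_n}}=\bar\Lambda(\Delta_n)+o_{\mathbb P_n}(1),\qquad
\bar\Lambda(z)=a^{-m'/2}e^{s|z|^2/2}\ge a^{-m/2}. \tag{12}
$$
By (11) and (12), the posterior of $h$ is within $o_{\mathbb P_n}(1)$ of $N(s\Delta_n,sI)$ in total variation.

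Let $e_n(h)$ be the difference between the two sides of (3). The law $N(s\Delta_n,sI)$ has density at most $a^{m/2}e^{|\Delta_n|^2/2}$ with respect to $w$. Hence it gives mass $o_{\mathbb P_n}(1)$ to $\{|e_n|>\delta\}$ for every $\delta>0$. In the exactly regular case, the same is true of $\{e_n\ne0\}$. Moving each point by at most $\delta$ changes the probability of a half-space under this law by at most $\delta$. So the posterior of the standardized functional in (3) is within $o_{\mathbb P_n}(1)$ of $N(s\Delta_n,sI)$ in the distance $d$.

Since $s\ge1/2$, the Kullback–Leibler divergence of $N(sz,sI)$ from $N(z,I)$ is
$$
\tfrac12\{m'(s-1-\log s)+(1-s)^2|z|^2\}\le\frac{m+|z|^2}{2a^2}.
$$
Apply Pinsker's inequality, undo the standardization, drop coordinates, and use the efficiency of the estimator. This gives
$$
D_{nm}(\nu_n)\le\frac{\sqrt{m+|\Delta_n|^2}}{a}+o_{\mathbb P_n}(1). \tag{13}
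$$

*Step 3: the risk of the local prior.* The function $\bar\Lambda$ is the density of $N(0,aI)$ with respect to $N(0,I)$. As in Step 2, the likelihood ratios in (12) are uniformly integrable, and their means tend to one. Thus $\mathbb P_{n,\nu_n}$ is contiguous to $\mathbb P_n$, and $\Delta_n$ converges in law to $N(0,aI)$ under $\mathbb P_{n,\nu_n}$. By (13),
$$
\limsup_n\mathbb P_{n,\nu_n}\{D_{nm}(\nu_n)>1/m\}\le t_m(a).
$$
Outside this event, the losses $L_1,\dots,L_m$ all vanish. Therefore (10) gives
$$
\limsup_nR(\nu_n,\nu_n)\le t_m(a)+2\lambda_{m+1}\le\frac{2\lambda_m}{m\,a^{m/2}}.
$$

*Step 4: transfer to $\theta_n$.* Keeping only the $m$th term of $R(\nu_n,\Pi_n)$, Theorem 4.1 yields
$$
\limsup_n\mathbb E_{n,\nu_n}\{D_{nm}(\Pi_n)-1/m\}_+^2\le\frac{8}{m\,a^{m/2}}.
$$
By (12), $f_{n,\theta_n}\le2a^{m/2}f_{n,\nu_n}$ with $\mathbb P_n$-probability tending to one. Hence
$$
\limsup_n\mathbb E_n\{D_{nm}(\Pi_n)-1/m\}_+^2\le16/m.
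$$
For $k\le m$ we have $D_{nk}\le D_{nm}$, so $\limsup_n\mathbb E_nD_{nk}(\Pi_n)\le1/m+4/\sqrt m$. The prior does not depend on $m$, and we may let $m\to\infty$. Efficiency of the estimator then gives (4). ∎

**Proof of Theorem 3.1(ii).** Enumerate the nondegenerate normal laws with rational parameters. Let $N(\hat\psi_{n,m},\hat V_{n,m})$ be the first whose $d_K$-distance from the posterior of $\psi_n^{(m)}$ is within $1/n$ of the infimum. This choice is measurable. If (4) holds, the triangle inequality shows that its $d_K$-distance from $N(T_n^{(m)},V_n^{(m)})$ tends to zero in probability. By affine invariance and the last fact in Section 2.1, so does the total variation distance. ∎

**Proof of Corollary 3.2.** Theorem 3.1(ii) shows that (b) implies (a). For the converse, we check regularity and construct a variance estimator. Fix $m$ and $\theta\in\Theta_0$, and suppress the superscripts $(m)$. Put $S=\mathrm{Cov}_\theta(\tilde\psi_\theta)$ and $g_h=h^TS^{-1/2}\tilde\psi_\theta$.

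Choose $g_1,g_2,\dots\in\mathcal T_\theta$ whose closure contains every $g_h$. Let $J_n\to\infty$ so slowly that, at $t=n^{-1/2}$, the errors in (5) for the first $m$ functionals and the paths of $g_1,\dots,g_{J_n}$ tend to zero uniformly. Given $h$, take the first $g_j$, $j\le J_n$, that is nearest to $g_h$. Let $\theta_n(h)$ be the point at $t=n^{-1/2}$ on its path. This map is measurable, and
$$
\sqrt n\big(f_{\theta_n(h)}^{1/2}-f_\theta^{1/2}\big)\to\tfrac12g_hf_\theta^{1/2}\ \text{ in }L_2,\qquad
\sqrt n\{\psi(\theta_n(h))-\psi(\theta)\}\to S^{1/2}h.
$$
The second limit is (3). By Lemma 3.10.11 of van der Vaart and Wellner (1996), the first implies that the log-likelihood ratio is $n^{-1/2}\sum_lg_h(X_l)-\frac12\mathbb E_\theta g_h^2+o_P(1)$. This is (2).

Let $b=\lfloor\sqrt n\rfloor$, and let $\xi_1,\dots,\xi_b$ be the values of $\hat\psi_b$ on disjoint blocks of $b$ observations. By (a) and Chebyshev's inequality, for each vector $u$,
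$$
-2\log\Big|\frac1b\sum_{j=1}^b\exp\big(\mathrm i\sqrt b\,u^T\xi_j\big)\Big|\longrightarrow u^TSu\qquad\text{in probability}.
$$
Taking $u=e_j$ and $u=e_j+e_k$ gives a consistent estimator of $S$. Replace it by the identity when it is undefined or not positive definite, and apply Theorem 3.1(i). ∎

### 6.3 Proof of Theorem 3.3 and Corollary 3.4

**Proof of Theorem 3.3.** Let $\delta_n=\sqrt{\eta_n}+n^{-1/6}$. Apply Theorem 4.1 with $\epsilon=1$ to the models for all sample sizes. Use the weights $\lambda_n=n$ and the losses
$$
L_n(\mathbf X_n,\rho)=\big\{d_{TV}\big(\rho(\psi\in\cdot),N(\hat\psi_n,\hat V_n)\big)-\delta_n\big\}_+.
$$
Call the resulting prior $\Pi$.

Fix $\theta$ satisfying (F), and let $B$ bound the three derivatives of $\ell_t$. Differentiation under the integral gives $\mathbb E_{\theta_t}\dot\ell_t=0$ and $\mathbb E_{\theta_t}\ddot\ell_t=-I_t$. Shrink $\tau$ so that $I_t\ge I_0/2$ and $B\tau\le I_0/8$. Let $\nu$ be the law of $\theta_t$ when $t$ has density $w(t)\propto(\tau^2-t^2)^{11}$ on $[-\tau,\tau]$.

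Draw $t$ from $w$ and the data from $\theta_t$, and put $S_n=n^{-1/2}\sum_l\dot\ell_t(X_l)$. By Hoeffding's inequality, the form of $w$, and (6), the following hold with probability $1-O(n^{-3})$:
$$
|t|\le\tau-n^{-1/4},\qquad |S_n|\le\log n,\qquad \Big|\frac1n\sum_l\ddot\ell_t(X_l)+I_t\Big|\le\frac{\log n}{\sqrt n},
$$
and the event in (6) does not occur.

Write a point of $[-\tau,\tau]$ as $u=t+h/\sqrt n$. On the event above, Taylor's formula gives two bounds for large $n$.

- If $|h|\le\log^2n$, the log-likelihood ratio of $u$ to $t$ is $hS_n-I_th^2/2+O(n^{-1/2}\log^6n)$, and $w(u)/w(t)=1+O(n^{-1/4}\log^2n)$.
- If $|h|>\log^2n$, it is at most $|h|\log n-I_th^2/4\le-I_th^2/8$, and $w(u)/w(t)=O(n^3)$.

So the posterior of $h$ is within $O(n^{-1/4}\log^2n)$ of $N(S_n/I_t,1/I_t)$ in total variation. Since $h=\sqrt n\{\psi(\theta_u)-\psi(\theta_t)\}$, the posterior of $\psi$ is within $O(\eta_n+n^{-1/4}\log^2n)$ of $N(\hat\psi_n,\hat V_n)$. For large $n$ this is at most $\delta_n$.

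Thus $L_n$ vanishes at the posterior of $\nu$ with probability $1-O(n^{-3})$. It follows that $R(\nu,\nu)<\infty$, and hence $R(\nu,\Pi)<\infty$.

Finally, restricting the mixture to $|t|\le1/n$ and using $|\dot\ell_t|\le B$ gives $f_{n,\nu}\ge(c/n)f_{n,\theta}$ for some $c>0$. Therefore
$$
\sum_n\mathbb E_\theta\,L_n\big(\mathbf X_n,\Pi(\cdot\mid\mathbf X_n)\big)^2\le c^{-1}R(\nu,\Pi)<\infty,
$$
so these losses tend to zero almost surely. ∎

**Proof of Corollary 3.4.** We verify (F), assuming without loss of generality that $s\le1$. Put $\tilde\psi_\theta=2(\theta-\int\theta^2)$ and $v_\theta=\int\tilde\psi_\theta^2\,\theta$, which is positive for nonconstant $\theta$. The equation
$$
\dot\theta_t=\theta_t\tilde\psi_{\theta_t}/v_{\theta_t}
$$
has a smooth vector field near $\theta$ in the Banach algebra $C^s[0,1]$. It therefore has a smooth local solution. The solution remains a positive density and satisfies $\frac{d}{dt}\psi(\theta_t)=1$, $I_t=1/v_{\theta_t}$ and $\dot\ell_t/I_t=\tilde\psi_{\theta_t}$. All bounds below are uniform along this curve, and we write $\theta$ for any of its points.

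Divide $[0,1]$ into $J=\lceil n/\log^4n\rceil$ equal bins. Let $K(x,y)$ equal $J$ if $x$ and $y$ share a bin, and $0$ otherwise. Let $\hat\psi_n$ be the average of $K(X_l,X_{l'})$ over $l\ne l'$. If $\theta_J$ denotes the bin averages of $\theta$, Hoeffding's decomposition reads
$$
\hat\psi_n=\int\theta_J^2+\frac2n\sum_l\Big\{\theta_J(X_l)-\int\theta_J^2\Big\}+U_n .
$$
The bias is $-\int(\theta-\theta_J)^2=O(J^{-2s})$, which is $O(n^{-1/2-c})$ for some $c>0$. By Hoeffding's inequality, the linear term differs from $n^{-1}\sum_l\tilde\psi_\theta(X_l)$ by $O(n^{-1/2}J^{-s}\log n)$ with probability $1-O(n^{-3})$.

The degenerate kernel of $U_n$ has supremum $O(J)$ and second moment $O(J)$. Lemma A.2 with $y=3\log n$ gives $\sqrt n\,U_n=O(1/\log n)$ with probability $1-O(n^{-3})$.

Let $\hat\theta$ be the histogram with $\lceil n^{1/3}\rceil$ equal bins. With probability $1-O(n^{-3})$, its uniform error is $O(n^{-s/3}+n^{-1/6}\log n)$. Put $n\hat V_n=\max(v_{\hat\theta},1/n)$. Then (6) holds with $\eta_n=(\log n)^{-1/2}$. ∎

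### 6.4 Proof of Theorems 3.5 and 3.6

**Proof of Theorem 3.5.** Put $k=9n$, $b=\min(1,C^2/3)$ and $a^2=b/(k\sqrt n)$, so that $a\le Ck^{-3/4}$. For $\sigma\in\{-1,1\}^k$, define $\Omega_\sigma$ by $D=I$ and $a_{j+1,1}=a\sigma_j$ for $j\le k$, with all other entries of $A$ zero.

Each row of $A$ has at most one nonzero entry, at lag at most $k$, and $\|A\|=a\sqrt k\to0$. Hence $I_p$ and every $\Omega_\sigma$ belong to $\mathcal U(\epsilon_0,\gamma)$ for large $n$. The $(1,1)$ entry of $\Omega_\sigma$ is $1+b/\sqrt n$.

Let $\mathbb P_0$ be the law of the sample under $I_p$, and let $\bar{\mathbb P}$ be the uniform mixture of its laws under the $\Omega_\sigma$. Gaussian integration gives
$$
1+\chi^2(\bar{\mathbb P},\mathbb P_0)=E(1-2a^2S)^{-n/2},
$$
where $S$ is a sum of $k$ independent uniform signs. For $|y|\le1/4$ we have $-\frac12\log(1-2y)\le y+2y^2$. So, for large $n$, the right side is at most
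$$
E\exp\Big(\frac{bS}{3\sqrt k}+\frac{2b^2S^2}{k^2}\Big)\longrightarrow e^{b^2/18}.
$$
The limit follows from the central limit theorem and uniform integrability, since $S/\sqrt k$ is sub-Gaussian and $S^2/k^2\le1$. Thus
$$
\limsup_n d_{TV}(\bar{\mathbb P},\mathbb P_0)\le\tfrac12(e^{b^2/18}-1)^{1/2}\le b/6.
$$

Suppose that (4) held uniformly. Theorem 3.1(ii) would give a statistic $\hat\omega=T_{n,11}+o_P(n^{-1/2})$ along every sequence in the class. With $Z\sim N(0,1)$, the central limit theorem would then give
$$
\mathbb P_0(\hat\omega\le1)\to\tfrac12,\qquad \bar{\mathbb P}(\hat\omega\le1)\to P(Z\le-b/\sqrt2)\le\tfrac12-\tfrac b5 .
$$
This contradicts the total variation bound. ∎

**Proof of Theorem 3.6.** It suffices to show that every sequence $\Omega=\Omega_n$ in the class is exactly regular, and that one estimator is efficient at all such sequences. Theorem 3.1(i) then gives convergence along every sequence, which is the stated uniformity.

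*Exact regularity.* Fix $m$ and suppress the superscripts. The matrix $nV_n$ is the covariance of the listed products $Y_{li}Y_{lj}$, and its eigenvalues lie in $[\epsilon_0^2,2\epsilon_0^{-2}]$. These products have bounded fourth moments, so $\Delta_n$ converges in law to $N(0,I)$.

Given $h$, let $c=V_n^{-1/2}h$ and
$$
H=\frac1n\sum_{(ij)}c_{ij}\,\Omega(e_ie_j^T+e_je_i^T)\Omega,\qquad B=\Omega^{-1/2}H\Omega^{-1/2},
$$
where the sum runs over the first $m$ listed pairs. By (7), the listed entries of $H$ form the vector $V_nc=V_n^{1/2}h$, and $\|B\|_F^2=2|h|^2/n$. Put $\Omega(h)=\Omega+H$ when $2|h|^2<n$, and $\Omega(h)=\Omega$ otherwise. Then (3) is an equality for large $n$. The log-likelihood ratio is
$$
\frac n2\log\det(I+B)-\frac12\sum_lX_l^THX_l=h^T\Delta_n-\frac{|h|^2}{2}+O(n^{-1/2}),
$$
which is (2).

*The estimator.* We use a windowed form of the residual estimator of Ren et al. (2015), related to the local inversion of Liu and Ren (2020). Fix a pair $(i,j)$, and put
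$$
k=\lfloor n/\log n\rfloor,\qquad F=\{i,j\},\qquad W=\{u\le p:\min(|u-i|,|u-j|)\le k\}.
$$
Then $q=|W\setminus F|=o(n)$. Let $P$ project onto the span of the data columns in $W\setminus F$, and let $\mathbf X_F$ contain the columns in $F$. Define $\hat\omega_{ij}$ as the $(i,j)$ entry of $G^{-1}$, where
$$
G=\mathbf X_F^T(I-P)\mathbf X_F/(n-q).
$$

Let $\Sigma=\Omega^{-1}$ and $K=\{(\Sigma_{WW})^{-1}\}_{FF}$. The eigenvalues of $K$ lie in $[\epsilon_0,\epsilon_0^{-1}]$. Let the rows $E_l$ of $E$ be the population residuals of $X_{lF}$ on $X_{l,W\setminus F}$. They are i.i.d. $N(0,K^{-1})$ and independent of $P$. Moreover,
$$
(n-q)G=E^TE-E^TPE,\qquad E^TPE=qK^{-1}+O_P(\sqrt q).
$$
Hence $G=E^TE/n+o_P(n^{-1/2})$. Expanding the inverse gives
$$
G^{-1}-K=K-\frac1n\sum_l\tilde Y_l\tilde Y_l^T+o_P(n^{-1/2}),\qquad
\tilde Y_l=KE_l=\{(\Sigma_{WW})^{-1}X_{lW}\}_F. \tag{14}
$$

Since $\mathrm{Cov}(Y_l,X_l)=I$, we have $\tilde Y_l=\mathbb E(Y_{lF}\mid X_{lW})$. Therefore $\Omega_{FF}-K=\mathrm{Cov}(Y_{lF}-\tilde Y_l)$. Compare this best predictor with the one obtained by truncating the rows of $\Omega$ to $W$. Lemma A.1 gives
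$$
\mathrm{tr}(\Omega_{FF}-K)\le\epsilon_0^{-1}\sum_{v\in F}\sum_{u\notin W}\omega_{uv}^2=O(k^{1-2\alpha})=o(n^{-1/2}),
$$
because $\alpha>3/4$. So $K=\Omega_{FF}+o(n^{-1/2})$, and the variance of $Y_{li}Y_{lj}-\tilde Y_{li}\tilde Y_{lj}$ tends to zero. Now (14) yields
$$
\hat\omega_{ij}=T_{n,ij}+o_P(n^{-1/2}).
$$

This holds for any sequence of pairs. Substituting these estimates into the formula for $V_n$ gives a consistent variance estimator, which we replace by the identity if it is not positive definite. The resulting estimator is efficient and does not depend on $\epsilon_0$ or $\gamma$. ∎

## Appendix: Auxiliary Results

**Lemma A.1.** *Let $\Omega\in\mathcal U(\epsilon_0,\gamma)$ and $\Gamma_k=\sum_{j\ge k}\gamma(j)^2$. For every $v$ and every $k\ge1$,*
$$
\sum_{u:\,|u-v|>k}\omega_{uv}^2\le4\epsilon_0^{-4}\,\Gamma_k .
$$

**Proof.** Put $L=I-A$. The diagonal entries of $D$ are conditional variances, so they lie in $[\epsilon_0,\epsilon_0^{-1}]$. Hence $\|L\|\le\epsilon_0^{-1}$. We have $\Omega e_v=L^Tc$ with $c=D^{-1}Le_v$, and $|c|\le\epsilon_0^{-2}$.

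Write $c=c'+c''$, where $c'$ is supported on $[v,v+k]$ and $c''$ on the indices above $v+k$. For $u>v+k$ we have $|a_{uv}|\le\gamma(u-v-1)$. This gives $|L^Tc''|\le\epsilon_0^{-2}\Gamma_k^{1/2}$.

The vector $L^Tc'$ vanishes above $v+k$. Its coordinates below $v-k$ have $\ell_1$ norm at most
$$
\sum_{u=v}^{v+k}|c_u|\,\gamma(k+u-v)\le\epsilon_0^{-2}\Gamma_k^{1/2}.
$$
Adding the two bounds and squaring proves the lemma. ∎

The next lemma is a weakened form of the exponential inequality for degenerate U-statistics (Giné and Nickl, 2016, Theorem 3.4.8).

**Lemma A.2.** *Let $X_1,\dots,X_n$ be i.i.d., and let $\kappa$ be a bounded symmetric kernel with $\mathbb E\kappa(x,X_1)=0$ for all $x$. Put $\|\kappa\|_2^2=\mathbb E\kappa(X_1,X_2)^2$. There is a universal constant $c$ such that, for $y\ge1$,*
$$
\mathbb P\Big(\Big|\sum_{l<l'}\kappa(X_l,X_{l'})\Big|>c\big(ny\|\kappa\|_2+\sqrt n\,y^2\|\kappa\|_\infty\big)\Big)\le ce^{-y}.
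$$

## References

Bickel, P. J. and Kleijn, B. J. K. (2012). The semiparametric Bernstein–von Mises theorem. *Ann. Statist.* 40.

Bickel, P. J. and Levina, E. (2008). Regularized estimation of large covariance matrices. *Ann. Statist.* 36.

Bickel, P. J. and Ritov, Y. (1988). Estimating integrated squared density derivatives: sharp best order of convergence estimates. *Sankhyā A* 50.

Castillo, I. (2012). A semiparametric Bernstein–von Mises theorem for Gaussian process priors. *Probab. Theory Related Fields* 152.

Castillo, I. and Rousseau, J. (2015). A Bernstein–von Mises theorem for smooth functionals in semiparametric models. *Ann. Statist.* 43.

Duanmu, H., Roy, D. M. and Smith, A. (2023). Existence of matching priors on compact spaces yielding confidence regions. *Biometrika* 110.

Ekeland, I. (1974). On the variational principle. *J. Math. Anal. Appl.* 47.

Gao, C. and Zhou, H. H. (2016). Bernstein–von Mises theorems for functionals of the covariance matrix. *Electron. J. Stat.* 10.

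Giné, E. and Nickl, R. (2016). *Mathematical Foundations of Infinite-Dimensional Statistical Models.* Cambridge University Press.

Hoffmann, M., Rousseau, J. and Schmidt-Hieber, J. (2015). On adaptive posterior concentration rates. *Ann. Statist.* 43.

Lee, K. and Lee, J. (2017). Estimating large precision matrices via modified Cholesky decomposition. arXiv:1707.01143.

Lee, K. and Lee, J. (2018). Optimal Bayesian minimax rates for unconstrained large covariance matrices. *Bayesian Anal.* 13.

Lindsay, B. G. (1983). The geometry of mixture likelihoods: a general theory. *Ann. Statist.* 11.

Liu, Y. and Ren, Z. (2020). Minimax estimation of large precision matrices with bandable Cholesky factor. *Ann. Statist.* 48.

Maleki, A. et al. (2026). High-dimensional statistics: reflections on progress and open problems. arXiv:2605.05076.

Müller, U. K. and Norets, A. (2016). Coverage inducing priors in nonstandard inference problems. *J. Amer. Statist. Assoc.* 111.

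Ray, K. and van der Vaart, A. W. (2020). Semiparametric Bayesian causal inference. *Ann. Statist.* 48.

Ren, Z., Sun, T., Zhang, C.-H. and Zhou, H. H. (2015). Asymptotic normality and optimalities in estimation of large Gaussian graphical models. *Ann. Statist.* 43.

Ritov, Y., Bickel, P. J., Gamst, A. C. and Kleijn, B. J. K. (2014). The Bayesian analysis of complex, high-dimensional models: can it be CODA? *Statist. Sci.* 29.

Robins, J. M. and Ritov, Y. (1997). Toward a curse of dimensionality appropriate (CODA) asymptotic theory for semi-parametric models. *Stat. Med.* 16.

van der Vaart, A. W. (1998). *Asymptotic Statistics.* Cambridge University Press.

van der Vaart, A. W. and Wellner, J. A. (1996). *Weak Convergence and Empirical Processes.* Springer.

Yiu, A., Fong, E., Holmes, C. and Rousseau, J. (2025). Semiparametric posterior corrections. *J. R. Stat. Soc. Ser. B* 87.
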